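\documentclass[a4paper,11pt,fleqn]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\DD}{\mathcal D'}
\newcommand{\EE}{\mathcal E'}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}
\newcommand{\ssupp}{\mathop{\rm sing\,supp}\nolimits}
\newcommand{\lara}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation*}{Notation}
}

\begin{document}

\par\noindent{\LARGE\bf
Parameter-dependent linear partial differential\\ equations and $P$-convexity for singular supports
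\par}

\vspace{7mm}\par\noindent\hspace*{8mm}\parbox{140mm}{\small
For every linear partial differential operator $P(D)$ with constant coefficients,
we characterize geometrically the open sets that are $P$-convex for singular supports.
They are the sets whose boundary distance satisfies the minimum principle
along a family of subspaces determined algebraically by~$P$.
The necessity of this condition goes back to H\"ormander's work of 1972,
whereas its sufficiency was known only in special cases.
We deduce a necessary and sufficient condition for the distributional solvability,
on an arbitrary open set, of any constant-coefficient equation or square system with real parameters.
For homogeneous operators we also settle the problem without parameters
and show that adding parameters never destroys solvability.
The proofs rest on a theorem on propagation of singularities that needs no assumption on the characteristics.
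}\par\vspace{6mm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}\label{sec:intro}

Let $P$ be a nonconstant complex polynomial in $n$ variables, and $D=-i\p$.
On a convex open set $X\subseteq\R^n$, the equation
\begin{equation}\label{eq:plain}
P(D)u=f
\end{equation}
has a solution $u\in\DD(X)$ for each $f\in\DD(X)$.
On other open sets, solvability is governed by two notions.
The set~$X$ is \emph{$P$-convex for supports} if for each compact $K\subset X$ there is a compact $K'\subset X$ such that
\[
u\in{\rm C}^\infty_{\rm c}(X),\quad \supp P(-D)u\subseteq K\quad\Longrightarrow\quad\supp u\subseteq K'.
\]
It is \emph{$P$-convex for singular supports} if $K'$ can be chosen so that
\[
u\in\EE(X),\quad \ssupp P(-D)u\subseteq K\quad\Longrightarrow\quad\ssupp u\subseteq K'.
\]
We will use the following theorem of H\"ormander, see \cite{H1962} and \cite[Sections~10.6 and~10.7]{H1983}.

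\begin{itemize}
\item[(H1)]
\emph{The operator $P(D)$ is surjective on $\DD(X)/{\rm C}^\infty(X)$ if and only if $X$ is $P$-convex for singular supports.
It is surjective on $\DD(X)$ if and only if $X$ is $P$-convex both for supports and for singular supports.}
\end{itemize}

Both notions quantify over spaces of functions or distributions, and they do not tell what the good sets look like.
For ordinary differential equations in~$x$ with a parameter~$t$ on a planar domain,
Boyko, Kunzinger and Popovych~\cite{BKP} gave an answer in terms of the domain alone.
All such equations are classically solvable exactly when each connected component of the domain is \emph{$x$-simple},
i.e., meets every line $t={\rm const}$ in an interval or not at all.
They also pointed to the analogy with $P$-convexity and to the distributional version of the problem.
Here we consider this version for partial differential equations,
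\begin{equation}\label{eq:param}
P(D_x)u(t,x)=f(t,x),\qquad (t,x)\in\Omega\subseteq\R^k\times\R^n,\quad k\geqslant1,
\end{equation}
with no restriction on the polynomial~$P$ or on the open set~$\Omega$.
For $\Omega=\R\times X$ this is the problem of parameter dependence of Bonet and Doma\'nski~\cite{BD}.
Kalmes~\cite{K2012a} showed that for $n\geqslant3$ it does not reduce to the solvability of~\eqref{eq:plain} on~$X$.

A general necessary condition has long been available. For a linear subspace $W\subseteq\R^n$, put
$\tilde P_W(\xi,r):=\sup\{|P(\xi+\eta)|\mid\eta\in W,\,|\eta|\leqslant r\}$, $\tilde P:=\tilde P_{\R^n}$, and
\begin{equation}\label{eq:sigma}
\sigma_P(W):=\inf_{r\geqslant1}\,\liminf_{|\xi|\to\infty}\frac{\tilde P_W(\xi,r)}{\tilde P(\xi,r)},\qquad
\sigma^0_P(W):=\inf_{r\geqslant1}\,\inf_{\xi}\frac{\tilde P_W(\xi,r)}{\tilde P(\xi,r)},
\end{equation}
where $\xi$ runs through~$\R^n$.
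The first quantity was introduced by H\"ormander~\cite{H1972};
the second was applied to parameter dependence by Frerick and Kalmes~\cite{FK}.
The next statement is contained in \cite[Theorem~11.3.1 and Corollary~11.3.2]{H1983}.
The minimum principle is recalled in Definition~\ref{def:MP}.

\begin{itemize}
\item[(H2)]
\emph{Let $E$ be a linear subspace with $\sigma_P(E^\perp)=0$.
Then the equation $P(D)u=0$ has a solution on~$\R^n$ with $\ssupp u=E$,
and every open set that is $P$-convex for singular supports satisfies the minimum principle along~$E$.}
\end{itemize}

To our knowledge, geometric characterizations of $P$-convexity for singular supports existed only in special situations.
These include the plane~\cite{K2011,K2012b},
certain operators with simple characteristics, notably those of real principal type~\cite{DH},
and operators whose singularities are governed by a single subspace,
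such as those that act along a subspace and are elliptic there~\cite{K2019}.
The closest general result is H\"ormander's analogue of Holmgren's theorem:
smoothness of solutions continues across a hypersurface whose normal~$N$ satisfies $\sigma_P(\R N)\ne0$ \cite[Section~11.3]{H1983}.
It controls only the normals of singular supports.

We prove that the necessary conditions in~(H2), taken together, are sufficient
for every~$P$ and every~$X$ (Theorem~\ref{thm:convex}).
It follows that~\eqref{eq:param} is solvable for all $f\in\DD(\Omega)$
if and only if $\Omega$ satisfies the minimum principle along all the subspaces $\{0\}\times E$ with $\sigma^0_P(E^\perp)=0$
(Theorem~\ref{thm:param}).
This gives a complete geometric answer to the problem of Bonet and Doma\'nski.
For homogeneous~$P$ we also characterize the solvability of~\eqref{eq:plain} itself, and we show that it always implies parameter dependence.
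For general~$P$ without parameters, $P$-convexity for supports remains a separate condition, which we do not characterize;
see~\cite{CK,K2019} for results on it.

The main tool is a theorem on propagation of singularities (Theorem~\ref{thm:prop}).
We attach to each singular point a set of limits of rescalings of~$P$
and select a limit that depends on as few variables as possible.
Minimality forces a kind of analyticity in these variables,
and the maximum principle then spreads the singularity along them.
Several ingredients are borrowed.
Logarithmic frequency scales are used in~\cite{H1972}, and localizations of polynomials in~\cite{ABG}.
Gaussian transforms with plurisubharmonic weights come from analytic microlocal analysis~\cite{Sj}.
The passage from partial analyticity to propagation is modelled on the microlocal Holmgren theorems
of Bony and Kashiwara in second and higher microlocalization, cf.~\cite{Le,Li,Sj}.
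The selection of a minimal limit resembles Federer's dimension reduction.

\begin{notation*}
The polynomial~$P$ has degree $m\geqslant1$.
For a nonzero polynomial~$Q$ of degree at most~$m$, we write $[Q]$ for its class modulo nonzero constant factors.
These classes form a compact projective space, on which we fix a metric.
The lowest nonzero homogeneous part of~$Q$ is denoted by~$Q^\flat$, and
\[
\Lambda(Q):=\{\eta\in\R^n\mid Q(\,\cdot+s\eta)=Q\ \mbox{for all}\ s\in\R\}.
\]
For an open set~$X$, $d_X(x)$ is the Euclidean distance from~$x$ to the complement of~$X$, with $d_{\R^n}=+\infty$.
The boundary of a subset~$K$ of an affine subspace~$L$, relative to~$L$, is~$\p_LK$.
For $z\in\CC^n$ we set $z^2:=z_1^2+\dots+z_n^2$.
\end{notation*}

Section~\ref{sec:subspaces} contains the geometric and algebraic preliminaries.
Limit symbols of singularities are introduced in Section~\ref{sec:symbols},
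and Section~\ref{sec:prop} uses them to prove the propagation theorem.
The solvability criteria are derived in Section~\ref{sec:existence} and carried over to systems in Section~\ref{sec:systems}.
Appendix~\ref{sec:appendix} supplies the estimates that relate Gaussian transforms to singular supports.

\section{Minimum principle and bicharacteristic subspaces}\label{sec:subspaces}

\begin{definition}\label{def:MP}
An open set $X\subseteq\R^n$ satisfies the \emph{minimum principle along} a linear subspace $E\ne\{0\}$ if
\[
\min_Kd_X=\min_{\p_LK}d_X
\]
for every affine subspace $L=x+E$ and every nonempty compact set $K\subset L\cap X$.
\end{definition}

For a line~$E$, this means that $d_X$ is quasiconcave on each segment in~$X$ parallel to~$E$.
A connected open subset of the $(t,x)$-plane satisfies the minimum principle along the $x$-axis
exactly when it is $x$-simple; see \cite[Theorems~10.8.3 and~10.8.5]{H1983}.

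\begin{lemma}\label{lem:MP}
{\rm(i)} The minimum principle along~$E$ implies the minimum principle along every larger subspace.

{\rm(ii)} Every open subset of~$\R^n$ satisfies the minimum principle along~$\R^n$.

{\rm(iii)} Let $T\subseteq\R^k$ be open and nonempty.
Then $T\times X$ satisfies the minimum principle along $\{0\}\times E$ if and only if $X$ satisfies it along~$E$.
\end{lemma}

\begin{proof}
(i) Let $K$ lie in an affine subspace~$L_1$ whose direction contains~$E$, and let $x$ minimize $d_X$ on~$K$.
For $L=x+E$ we have $\p_L(K\cap L)\subseteq\p_{L_1}K$, which gives the claim.

(ii) If $X\ne\R^n$, then $d_X$ strictly decreases towards a nearest boundary point, so it has no local minima in~$X$.

(iii) Since $d_{T\times X}(t,x)=\min\{d_T(t),d_X(x)\}$, the condition on~$X$ is sufficient.
Conversely, suppose that $\rho:=d_X(x_0)=\min_Kd_X<\min_{\p_LK}d_X$ with $x_0\in K$.
Let $e$ be the unit vector pointing from~$x_0$ to a nearest point of~$\p X$.
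For $0<s<\rho$ we have $K+se\subset X$ and $d_X(x_0+se)=\rho-s$, while $d_X>\rho-s$ on $\p_LK+se$.
If $t\in T$ and $\rho-s<d_T(t)$, then the set $\{t\}\times(K+se)$ violates the minimum principle for $T\times X$.
\end{proof}

\begin{definition}
We call a linear subspace $E\subseteq\R^n$ \emph{bicharacteristic} for~$P$ if $\sigma_P(E^\perp)=0$.
The family of these subspaces is denoted by~$\cB(P)$, and the family of subspaces with $\sigma^0_P(E^\perp)=0$ by~$\cB^0(P)$.
\end{definition}

Clearly $\cB(P)\subseteq\cB^0(P)$. Neither family contains~$\{0\}$, and neither changes when $P(\xi)$ is replaced by~$P(-\xi)$.
The quotient in~\eqref{eq:sigma} is a continuous function of the class $[P(\xi+r\,\cdot)]$,
and the zeros of this function are the classes of polynomials vanishing on~$W$.
Hence $E\in\cB^0(P)$ if and only if some limit of classes $[P(\xi+r\,\cdot)]$ with $\xi\in\R^n$ and $r\geqslant1$ vanishes on~$E^\perp$.

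\begin{example}\label{ex:heat}
For $n=1$ we have $\cB^0(P)=\{\R\}$.
Next, use variables $(s,y)\in\R\times\R^d$ with dual variables $(\alpha,\beta)$, and let $P=a\alpha+|\beta|^2$.
This is the heat operator for $a=i$ and the Schr\"odinger operator for $a=1$. Its rescalings are
\[
P(\alpha_0,\beta_0)+ra\alpha+2r\lara{\beta_0}{\beta}+r^2|\beta|^2.
\]
One limit is~$|\beta|^2$, and limits of degree two can vanish only on subspaces of $\{\beta=0\}$.
Limits of degree one have the form $\lara e\beta+c$ with real $e\ne0$.
They require $|\beta_0|/r\to\infty$ and $P(\alpha_0,\beta_0)=O(r|\beta_0|)$.
This is impossible for $a=i$, whereas for $a=1$ every $\lara e\beta$ occurs.
Thus, the only minimal element of~$\cB^0(P)$ for the heat operator is the hyperplane $\{s=0\}$.
For the Schr\"odinger operator the minimal elements are the lines in this hyperplane.
\end{example}

The next two lemmas are standard in substance, cf.\ \cite[Section~11.3]{H1983} and~\cite{ABG}.

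\begin{lemma}\label{lem:TS}
Suppose that $|\xi_\nu|\to\infty$, $\lambda_\nu\to\infty$, $\lambda_\nu=O(\log^2|\xi_\nu|)$ and $[P(\xi_\nu+\lambda_\nu\,\cdot)]\to[Q]$.
If $Q$ vanishes on a linear subspace $W\subseteq\R^n$, then $\sigma_P(W)=0$.
\end{lemma}

\begin{proof}
Assume that $\sigma_P(W)>c>0$. Then
\[
R(r):=\sup\big(\{0\}\cup\{|\xi|\mid\tilde P_W(\xi,r)\leqslant c\tilde P(\xi,r)\}\big)
\]
is finite for each $r\geqslant1$.
By the Tarski--Seidenberg theorem the function~$R$ is semialgebraic, so $R(r)\leqslant r^M$ for some~$M$ and all large~$r$.
Since $Q$ vanishes on~$W$, we get $|\xi_\nu|\leqslant R(\lambda_\nu)\leqslant\lambda_\nu^M$ for large~$\nu$.
This contradicts the bound on~$\lambda_\nu$.
\end{proof}

\begin{lemma}\label{lem:loc}
For any $Q\ne0$ we have $[Q(\mu\,\cdot)]\to[Q^\flat]$ as $\mu\downarrow0$, and $\Lambda(Q^\flat)\supseteq\Lambda(Q)$.
If $Q$ is homogeneous, $\theta\in\R^n$ and $Q_\theta:=Q(\theta+\cdot)^\flat$, then $\Lambda(Q_\theta)\supseteq\Lambda(Q)+\R\theta$.
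\end{lemma}

\begin{proof}
The convergence is obvious, and invariance along a subspace is preserved by translations, dilations and limits.
It remains to show that $\theta\in\Lambda(Q_\theta)$. By homogeneity,
\[
Q\big(\theta+\mu(\zeta+s\theta)\big)=(1+\mu s)^{\deg Q}\,Q\Big(\theta+\frac{\mu\zeta}{1+\mu s}\Big).
\]
Dividing by $\mu^{\deg Q_\theta}$ and letting $\mu\downarrow0$, we obtain $Q_\theta(\zeta+s\theta)=Q_\theta(\zeta)$.
\end{proof}

\section{Limit symbols of singularities}\label{sec:symbols}

Throughout this section we fix $u\in\EE(\R^n)$ and put $f:=P(D)u$.
For $w\in\EE(\R^n)$ and $\lambda>0$, consider the Gaussian transform
\[
T_\lambda w(x,\xi):=\big\langle w(y),\,e^{i\lara{x-y}{\xi}-\lambda|x-y|^2/2}\big\rangle,\qquad x,\xi\in\R^n.
\]
Since $u$ has finite order, there are constants $C$ and~$M$ such that
\begin{equation}\label{eq:poly}
|T_\lambda u(x,\xi)|\leqslant C(|\xi|+\lambda)^M\quad\mbox{for all}\quad x,\xi\in\R^n,\ \lambda\geqslant1.
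\end{equation}

We will take $\lambda$ slightly larger than $\log|\xi|$.
Then powers of~$|\xi|$ are subexponential in~$\lambda$, while the smooth parts of $u$ and~$f$ are still exponentially small.
To make this precise, choose functions $g_1,g_2,\ldots\in{\rm C}^\infty_{\rm c}(\R^n)$
such that each of $u$ and~$f$ coincides with some~$g_l$ near any point outside its singular support.
Choose numbers $s_j\geqslant e^j$ with $s_{j+1}\geqslant2s_j$ such that
$\int_{|\eta|\geqslant s/2}|\hat g_l|\,{\rm d}\eta\leqslant s^{-j}$ for $l\leqslant j$ and $s\geqslant s_j$.
Define $\omega(s):=j\log s$ for $s_j\leqslant s<s_{j+1}$.
Then $\omega(s)/\log s\to\infty$, $\omega(s)\leqslant\log^2s$, and for each~$l$
\begin{equation}\label{eq:omega}
\int_{|\eta|\geqslant s/2}|\hat g_l(\eta)|\,{\rm d}\eta\leqslant e^{-\omega(s)}\quad\mbox{for all large}\ s.
\end{equation}
Moreover, $\omega(s')/\omega(s)\to1$ as $s\to\infty$, uniformly for $s/2\leqslant s'\leqslant2s$.

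\begin{definition}\label{def:adm}
A sequence $(\xi_\nu,\lambda_\nu)$ in $\R^n\times(0,\infty)$ is \emph{admissible with symbol}~$Q$ if
\begin{equation}\label{eq:adm}
\frac1{|\xi_\nu|}\to0,\qquad\frac{\log|\xi_\nu|}{\lambda_\nu}\to0,\qquad\frac{\lambda_\nu}{\omega(|\xi_\nu|)}\to0
\end{equation}
and $[P(\xi_\nu+\lambda_\nu\,\cdot)]\to[Q]$.
The \emph{decay functions} of this sequence are
\[
\Phi_\mu(x,\zeta):=\limsup_{\nu\to\infty,\ (x^*\!,\zeta^*)\to(x,\zeta)}
\frac1{\lambda_\nu}\log\big|T_{\mu\lambda_\nu}u(x^*,\xi_\nu+\lambda_\nu\zeta^*)\big|,\qquad x,\zeta\in\R^n,\quad 0<\mu\leqslant1,
\]
where the upper limit is taken jointly and $(x^*,\zeta^*)=(x,\zeta)$ is allowed.
We call $Q$ a \emph{limit symbol of~$u$ at~$x$} if it is the symbol of an admissible sequence with $\Phi_1(x,0)=0$.
The set of limit symbols at~$x$ is denoted by~$\cS(x)$.
\end{definition}

\begin{lemma}\label{lem:Phi}
The decay functions of an admissible sequence are upper semi-continuous and nonpositive, and they have the following properties.

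{\rm(i)} The function $\varphi(x-i\zeta):=\Phi_1(x,\zeta)+|\zeta|^2/2$ is plurisubharmonic on~$\CC^n$ or identically~$-\infty$.

{\rm(ii)} If $0<\mu<\mu'\leqslant1$, then
\begin{equation}\label{eq:semigroup}
\Phi_{\mu'}(x,\zeta)\leqslant\sup_{\theta\in\R^n}\Big(\Phi_\mu(x,\theta)-\frac{|\zeta-\theta|^2}{2(\mu'-\mu)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Upper semi-continuity follows from the definition.
By~\eqref{eq:poly} and~\eqref{eq:adm}, for fixed~$\mu$ and uniformly in $x$ and~$\theta$,
\begin{equation}\label{eq:subexp}
|T_{\mu\lambda_\nu}u(x,\xi_\nu+\lambda_\nu\theta)|\leqslant e^{o(\lambda_\nu)}(1+|\theta|)^M.
\end{equation}
Hence $\Phi_\mu\leqslant0$.

(i) The entire functions
\begin{equation}\label{eq:v}
v_\nu(z):=\big\langle u(y),\,e^{-i\lara y{\xi_\nu}-\lambda_\nu(z-y)^2/2}\big\rangle
\end{equation}
satisfy $|v_\nu(x-i\zeta)|=e^{\lambda_\nu|\zeta|^2/2}|T_{\lambda_\nu}u(x,\xi_\nu+\lambda_\nu\zeta)|$.
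The functions $\lambda_\nu^{-1}\log|v_\nu|$ are therefore plurisubharmonic (or identically~$-\infty$) and locally uniformly bounded above.
The function~$\varphi$ is the decreasing limit, as $j\to\infty$,
of the upper semi-continuous regularizations of $\sup_{\nu\geqslant j}\lambda_\nu^{-1}\log|v_\nu|$.

(ii) Put $s:=\mu'-\mu$. Writing $e^{-s\lambda_\nu|x^*-y|^2/2}$ as a Fourier integral, we get
\[
T_{\mu'\lambda_\nu}u(x^*,\xi_\nu+\lambda_\nu\zeta^*)=\Big(\frac{\lambda_\nu}{2\pi s}\Big)^{n/2}
\int T_{\mu\lambda_\nu}u(x^*,\xi_\nu+\lambda_\nu\theta)\,e^{-\lambda_\nu|\zeta^*-\theta|^2/(2s)}\,{\rm d}\theta.
\]
Let $b$ be a real number greater than the right hand side of~\eqref{eq:semigroup}.
Take $\nu$ large and $(x^*,\zeta^*)$ close to $(x,\zeta)$.
By~\eqref{eq:subexp}, the integral over the complement of a sufficiently large fixed ball is at most $e^{b\lambda_\nu}$ in modulus.
On the closed ball, the integrand is at most $e^{b\lambda_\nu}$ in modulus, by compactness and the definition of~$\Phi_\mu$.
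Thus $\Phi_{\mu'}(x,\zeta)\leqslant b$.
\end{proof}

The next lemma is proved in Appendix~\ref{sec:appendix}.
Its second part is the only place where the differential equation enters the proof of the propagation theorem.

\begin{lemma}\label{lem:detect}
{\rm(i)} The set $\cS(x)$ is nonempty if and only if $x\in\ssupp u$.

{\rm(ii)} If $x\notin\ssupp f$, then $\cS(x)$ contains no constant polynomial.
\end{lemma}

New limit symbols can be produced by rescaling once more.

\begin{lemma}\label{lem:diag}
Let $\Phi_\mu$ be the decay functions of an admissible sequence with symbol~$Q$.
Suppose that $x_j,\zeta_j\in\R^n$ and $\mu_j\in(0,1]$ satisfy
\[
x_j\to x,\qquad \mu_j^{-1}\Phi_{\mu_j}(x_j,\zeta_j)\to0,\qquad[Q(\zeta_j+\mu_j\,\cdot)]\to[Q'].
\]
Then $Q'\in\cS(x)$.
\end{lemma}

\begin{proof}
Fix~$j$ and consider the pairs $(\xi',\lambda'):=(\xi_\nu+\lambda_\nu\zeta^*,\mu_j\lambda_\nu)$ as $\nu\to\infty$ and $\zeta^*\to\zeta_j$.
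Since $|\xi'|/|\xi_\nu|\to1$, the three quotients in~\eqref{eq:adm} formed for $(\xi',\lambda')$ tend to zero.
Furthermore, $[P(\xi'+\lambda'\,\cdot)]\to[Q(\zeta_j+\mu_j\,\cdot)]$.
By the definition of~$\Phi_{\mu_j}$, we can therefore pick such a pair $(\xi'_j,\lambda'_j)$ and a point $x_j^*$
for which the three quotients, the distance between the two classes and $|x_j^*-x_j|$ are all less than~$1/j$, and
\[
\frac1{\lambda'_j}\log|T_{\lambda'_j}u(x_j^*,\xi'_j)|\geqslant\frac{\Phi_{\mu_j}(x_j,\zeta_j)}{\mu_j}-\frac1j.
\]
The sequence $(\xi'_j,\lambda'_j)$ is admissible with symbol~$Q'$, and its decay function of index~$1$ vanishes at~$(x,0)$.
\end{proof}

\begin{corollary}\label{cor:flat}
If $Q\in\cS(x)$, then $Q^\flat\in\cS(x)$.
\end{corollary}

\begin{proof}
Take an admissible sequence with symbol~$Q$ and $\Phi_1(x,0)=0$.
Since $\Phi_\mu$ is nonpositive and upper semi-continuous,
the inequality~\eqref{eq:semigroup} with $\mu'=1$ and $\zeta=0$ gives $\Phi_\mu(x,0)=0$ for all~$\mu$.
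Now apply Lemma~\ref{lem:diag} with $x_j=x$, $\zeta_j=0$ and $\mu_j=1/j$.
\end{proof}

\section{Propagation of singularities along bicharacteristic subspaces}\label{sec:prop}

For operators of real principal type, a singularity travels along a bicharacteristic line until it meets a singularity of the right hand side.
No statement of this form holds in general.

\begin{example}\label{ex:square}
Let $P=\xi_1\xi_2$ in~$\R^3$. The bicharacteristic subspaces are those that contain the $x_1$-axis or the $x_2$-axis.
The singular support of $u=\mathbf 1_{[0,1]^2}(x_1,x_2)\otimes\delta(x_3)$ is a square, and $P(D)u$ is supported at its four vertices.
Each translate of a bicharacteristic subspace through the center of the square
contains a line that leaves the square without meeting a vertex.
\end{example}

The following theorem allows for this behavior. The freedom in the choice of the set~$Z$ is what makes it global.

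\begin{theorem}\label{thm:prop}
Let $u\in\EE(\R^n)$, and let $Z$ be any nonempty subset of $\ssupp u\setminus\ssupp P(D)u$.
Then there exist a translate~$L$ of a subspace $E\in\cB(P)$ and a compact set $F\subseteq L\cap\ssupp u$ such that
\[
F\cap Z\ne\varnothing,\qquad \p_LF\cap Z=\varnothing.
\]
\end{theorem}

\begin{proof}
1.\ \emph{Choice of $L$ and~$F$.}
By Lemma~\ref{lem:detect}, the set $\bigcup_{x\in Z}\cS(x)$ is nonempty and contains no constants.
Choose an element~$Q$ of it for which $\dim\Lambda(Q)$ is maximal, say $Q\in\cS(x_0)$ with $x_0\in Z$.
In view of Corollary~\ref{cor:flat} and Lemma~\ref{lem:loc}, we may assume that $Q$ is homogeneous.
Fix an admissible sequence with symbol~$Q$ and $\Phi_1(x_0,0)=0$, and set
\[
E:=\Lambda(Q)^\perp,\qquad L:=x_0+E,\qquad F:=\{x\in L\mid\Phi_1(x,0)=0\}.
\]
Being homogeneous and nonconstant, $Q$ vanishes on~$\Lambda(Q)$. Hence $E\in\cB(P)$ by Lemma~\ref{lem:TS}.
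The set~$F$ contains~$x_0$ and is closed, because $\Phi_1$ is nonpositive and upper semi-continuous.
By Lemma~\ref{lem:detect}(i) it lies in $\ssupp u$, and so it is compact.

It remains to prove that an arbitrary point $x_1\in F\cap Z$ is an interior point of~$F$ relative to~$L$.
We denote by~$\zeta_E$ the orthogonal projection of $\zeta\in\R^n$ onto~$E$.

\medskip\noindent
2.\ \emph{Decay away from~$E^\perp$.}
We claim that there is $c\in(0,1]$ such that
\begin{equation}\label{eq:gap}
\Phi_\mu(x,\zeta)\leqslant-c\mu\quad\mbox{whenever}\quad|x-x_1|<c,\quad0<\mu\leqslant1,\quad\mu\leqslant|\zeta_E|\leqslant10\mu.
\end{equation}
Otherwise there are points $x^*_j\to x_1$, numbers $\mu_j\in(0,1]$ and vectors~$\zeta_j$
such that $\mu_j^{-1}\Phi_{\mu_j}(x^*_j,\zeta_j)\to0$ and the vectors $\theta_j:=(\zeta_j)_E/\mu_j$ satisfy $1\leqslant|\theta_j|\leqslant10$.
Passing to a subsequence, we have $\theta_j\to\theta\in E\setminus\{0\}$.
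Since $Q$ is homogeneous and invariant along~$E^\perp$,
\[
[Q(\zeta_j+\mu_j\,\cdot)]=[Q(\theta_j+\cdot)]\to[Q(\theta+\cdot)].
\]
Lemma~\ref{lem:diag} and Corollary~\ref{cor:flat} now yield $Q_\theta\in\cS(x_1)$.
By Lemma~\ref{lem:loc}, $\Lambda(Q_\theta)$ contains $\Lambda(Q)+\R\theta$.
As $x_1\in Z$, this contradicts the maximality of $\dim\Lambda(Q)$, and~\eqref{eq:gap} is proved.

\medskip\noindent
3.\ \emph{Induction over scales.}
Fix $x\in\R^n$ with $|x-x_1|<c$, a vector $y\in E$ with $|y|\leqslant c/10$, and $J\in\mathbb N$.
We show successively for $\mu=2^{-J},2^{-J+1},\dots,1$ that
\begin{equation}\label{eq:ind}
\Phi_\mu(x,\zeta)\leqslant2^{-J}+\frac\mu2|y|^2-\lara y\zeta\quad\mbox{whenever}\quad|\zeta_E|\leqslant10\mu.
\end{equation}
Note that $|\lara y\zeta|\leqslant c|\zeta_E|/10$.
For $\mu=2^{-J}$ the right hand side of~\eqref{eq:ind} is therefore nonnegative, and the inequality holds.
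Assume~\eqref{eq:ind} for some $\mu\leqslant1/2$, and let $|\zeta_E|\leqslant20\mu$.

If $|\zeta_E|\geqslant2\mu$, then~\eqref{eq:gap} gives $\Phi_{2\mu}(x,\zeta)\leqslant-2c\mu\leqslant-\lara y\zeta$, which suffices.

If $|\zeta_E|<2\mu$, we use~\eqref{eq:semigroup} with $\mu'=2\mu$.
For $|\theta_E|>10\mu$ we have $|\zeta-\theta|>8\mu$, and hence
\[
\Phi_\mu(x,\theta)-\frac{|\zeta-\theta|^2}{2\mu}\leqslant-32\mu\leqslant-\lara y\zeta.
\]
For $|\theta_E|\leqslant10\mu$, the induction hypothesis implies
\begin{align*}
\Phi_\mu(x,\theta)-\frac{|\zeta-\theta|^2}{2\mu}
&\leqslant2^{-J}+\frac\mu2|y|^2-\lara y\zeta+\Big(\lara y{\zeta-\theta}-\frac{|\zeta-\theta|^2}{2\mu}\Big)\\
&\leqslant2^{-J}+\mu|y|^2-\lara y\zeta.
\end{align*}
Thus~\eqref{eq:ind} holds with $2\mu$ in place of~$\mu$, which completes the induction.

\medskip\noindent
4.\ \emph{Maximum principle.}
In~\eqref{eq:ind} we take $\mu=1$ and $\zeta=y$, and let $J\to\infty$.
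This gives $\Phi_1(x,y)\leqslant-|y|^2/2$.
For the function~$\varphi$ of Lemma~\ref{lem:Phi} it means that
\[
\varphi(x-iy)\leqslant0\quad\mbox{whenever}\quad|x-x_1|<c,\quad y\in E,\quad|y|\leqslant c/10.
\]
On the other hand, $\varphi(x_1)=\Phi_1(x_1,0)=0$.
The restriction of~$\varphi$ to the complex affine subspace $x_1+E+iE$ is thus plurisubharmonic with a local maximum at~$x_1$,
and so it vanishes identically near~$x_1$.
In particular, $\Phi_1(x,0)=0$ for all $x\in L$ close to~$x_1$, as required.
\end{proof}

\begin{corollary}\label{cor:local}
Let $u\in\DD(X)$ and $P(D)u\in{\rm C}^\infty(X)$.
For each $x_0\in\ssupp u$ there is $E\in\cB(P)$ such that $\ssupp u$ contains a neighborhood of~$x_0$ in $x_0+E$.
\end{corollary}

\begin{proof}
Multiply~$u$ by a test function equal to one near~$x_0$, and take $Z=\{x_0\}$.
\end{proof}

This contains the continuation theorem quoted in the introduction.
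Indeed, if $\ssupp u$ lies on one side of a ${\rm C}^1$ hypersurface through~$x_0$ with normal~$N$,
then $N\in E^\perp$, and hence $\sigma_P(\R N)=0$.
The next corollary sharpens the classical fact that $\ssupp u$ lies in the convex hull of $\ssupp P(D)u$ for $u\in\EE(\R^n)$.

\begin{corollary}\label{cor:hull}
Let $K\subset\R^n$ be a compact set such that $L\setminus K$ has no bounded connected component
for any translate~$L$ of a bicharacteristic subspace.
If $u\in\EE(\R^n)$ and $\ssupp P(D)u\subseteq K$, then $\ssupp u\subseteq K$.
\end{corollary}

\begin{proof}
Otherwise we apply Theorem~\ref{thm:prop} to $Z=\ssupp u\setminus K$.
Then $\p_LF\subseteq K$, so the nonempty bounded set $F\setminus K$ is open and closed in $L\setminus K$.
This contradicts the assumption on~$K$.
\end{proof}

\begin{remark}
Bounded components cannot be allowed here.
Let $G$ be a bounded component of $L\setminus K$, and let $U$ be a neighborhood of~$K$.
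By~(H2) there is a solution~$u_0$ of $P(D)u_0=0$ with $\ssupp u_0=L$.
If $\chi\in{\rm C}^\infty_{\rm c}(\R^n)$ equals one near~$\overline G$ and is supported sufficiently close to~$\overline G$,
then $\ssupp P(D)(\chi u_0)\subset U$, whereas $\chi u_0$ is singular on all of~$G$.
\end{remark}

\section{Existence of distributional solutions\\ of equations with and without parameters}\label{sec:existence}

\begin{theorem}\label{thm:convex}
For any nonconstant polynomial~$P$ and any open set $X\subseteq\R^n$, the following are equivalent:
\begin{itemize}\itemsep=0ex
\item[{\rm(i)}] $P(D)$ is surjective on $\DD(X)/{\rm C}^\infty(X)$.
\item[{\rm(ii)}] $X$ is $P$-convex for singular supports.
\item[{\rm(iii)}] $X$ satisfies the minimum principle along every subspace~$E$ with $\sigma_P(E^\perp)=0$.
\end{itemize}
\end{theorem}

\begin{proof}
In view of (H1) and~(H2), only (iii)${}\Rightarrow{}$(ii) needs a proof.
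Let $K\subset X$ be compact and nonempty, and let $u\in\EE(X)$ satisfy $\ssupp P(-D)u\subseteq K$.
Corollary~\ref{cor:hull}, applied to $P(-D)$, shows that $S:=\ssupp u$ lies in the convex hull of~$K$.
This settles the case $X=\R^n$. In the remaining case it suffices to prove that $d_X\geqslant\min_Kd_X$ on~$S$,
since this inequality defines a compact subset of~$X$ within the convex hull of~$K$.

Suppose, to the contrary, that $S\ne\varnothing$ and $\rho:=\min_Sd_X<\min_Kd_X$.
The set $Z:=\{x\in S\mid d_X(x)=\rho\}$ is then nonempty and disjoint from~$K$.
Theorem~\ref{thm:prop} for $P(-D)$ provides a translate~$L$ of some $E\in\cB(P)$ and a compact set $F\subseteq L\cap S$
with $F\cap Z\ne\varnothing$ and $\p_LF\subseteq S\setminus Z$. Consequently,
\[
\min_Fd_X=\rho<\min_{\p_LF}d_X,
\]
which contradicts~(iii).
\end{proof}

In the presence of a parameter, this determines solvability completely.

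\begin{theorem}\label{thm:param}
Let $P$ be any nonconstant polynomial in $n$ variables, and let $\Omega\subseteq\R^k_t\times\R^n_x$ be any open set, where $k\geqslant1$.
The equation $P(D_x)u=f$ has a solution $u\in\DD(\Omega)$ for every $f\in\DD(\Omega)$
if and only if $\Omega$ satisfies the minimum principle along $\{0\}\times E$ for every subspace $E\subseteq\R^n$ with $\sigma^0_P(E^\perp)=0$.
\end{theorem}

\begin{proof}
Put $P^+(\tau,\xi):=P(\xi)$. We first compute $\cB(P^+)$, following \cite[Lemma~1]{FK}.
Let $W$ be a subspace of $\R^k\times\R^n$ with projection~$W'$ to~$\R^n$.
The projection of the unit ball of~$W$ is a bounded neighborhood of zero in~$W'$.
All norms on the polynomials of degree at most~$m$ on~$W'$ are equivalent,
so $\tilde P^+_W((\tau,\xi),r)$ and $\tilde P_{W'}(\xi,r)$ are comparable, uniformly in $\tau$, $\xi$ and~$r$.
Since $\tau$ may tend to infinity with $\xi$ fixed, we have $\sigma_{P^+}(W)=0$ if and only if $\sigma^0_P(W')=0$.
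It follows that $\cB(P^+)$ contains the subspaces $\{0\}\times E$ with $E\in\cB^0(P)$, and that each of its elements contains one of them.
By Lemma~\ref{lem:MP}(i) and Theorem~\ref{thm:convex},
the condition in the theorem holds if and only if $\Omega$ is $P^+$-convex for singular supports.

By~(H1), it remains to check that this property implies $P^+$-convexity for supports.
Let the compact set~$K'$ correspond to~$K$ in the definition for singular supports,
and let $u\in{\rm C}^\infty_{\rm c}(\Omega)$ satisfy $\supp P(-D_x)u\subseteq K$.
For $t_0\in\R^k$, the distribution $w:=\delta_{t_0}\otimes u(t_0,\cdot)$ belongs to $\EE(\Omega)$, and $P(-D_x)w$ is supported in~$K$. Hence
\[
\{t_0\}\times\supp u(t_0,\cdot)=\ssupp w\subseteq K'.
\]
As $t_0$ is arbitrary and $K'$ is closed, $\supp u\subseteq K'$.
\end{proof}

For $k=n=1$ the criterion is the $x$-simplicity of the connected components of~$\Omega$, as in~\cite{BKP}.
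Example~\ref{ex:heat} makes it explicit for the heat and Schr\"odinger equations with parameters.
For products we obtain the answer to the problem of parameter dependence.

\begin{corollary}\label{cor:product}
For nonempty open sets $T\subseteq\R^k$ and $X\subseteq\R^n$, the following are equivalent:
\begin{itemize}\itemsep=0ex
\item[{\rm(i)}] $P(D_x)$ is surjective on $\DD(T\times X)$.
\item[{\rm(ii)}] $X$ satisfies the minimum principle along every $E\in\cB^0(P)$.
\item[{\rm(iii)}] $P(D)$ is surjective on $\DD(X)$, and its kernel in ${\rm C}^\infty(X)$ has the property~$(\Omega)$ of Vogt and Wagner.
\end{itemize}
\end{corollary}

\begin{proof}
Theorem~\ref{thm:param} and Lemma~\ref{lem:MP}(iii) show that (i) is equivalent to~(ii).
In particular, (i) depends neither on~$T$ nor on~$k$.
It implies surjectivity on~$\DD(X)$: solve the equation with the right hand side $1\otimes f$,
and pair the solution in~$t$ with a test function of integral one.
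Finally, if $P(D)$ is surjective on~$\DD(X)$, then its smooth kernel has~$(\Omega)$
if and only if $P(D_x)$ is surjective on $\DD(\R\times X)$, by the results of~\cite{BD} and~\cite{DK}.
\end{proof}

The phenomenon found in~\cite{K2012a} is thus caused by the difference between $\cB^0(P)$ and~$\cB(P)$.
It does not occur for homogeneous operators, whatever the multiplicities of their characteristics.

\begin{corollary}\label{cor:hom}
Let $P$ be homogeneous.
Then $P(D)$ is surjective on~$\DD(X)$ if and only if $X$ satisfies the minimum principle along every $E\in\cB(P)$.
In this case all the assertions of Corollary~\ref{cor:product} hold.
In particular, $P$-convexity for singular supports implies $P$-convexity for supports.
\end{corollary}

\begin{proof}
Necessity follows from (H1) and~(H2).
For the rest it suffices, by Lemma~\ref{lem:MP}(ii) and Corollary~\ref{cor:product},
to show that $\sigma^0_P(W)=0$ implies $\sigma_P(W)=0$ when $W\ne\{0\}$.
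Since $[P(\xi+r\,\cdot)]=[P(\xi/r+\cdot)]$, there are $\xi_\nu$ with $\tilde P_W(\xi_\nu,1)/\tilde P(\xi_\nu,1)\to0$.
If this sequence is unbounded, we are done.
Otherwise $P$ vanishes on $\xi+W$ for a limit point~$\xi$, and then $\tilde P_W(\cdot,1)$ vanishes on the unbounded set $\xi+W$.
\end{proof}

As an explicit case, let $P$ be homogeneous and hyperbolic.
Then $P$ has no zeros in $\R^n\pm i\Gamma$ for some nonempty open convex cone~$\Gamma$,
and the product~$P_*$ of its distinct irreducible factors can be normalized to be real; see~\cite{ABG}.
Denote by~$\mathcal R$ the closure of the set of lines $\R\nabla P_*(\xi)$, where $\xi\in\R^n$, $P_*(\xi)=0$ and $\nabla P_*(\xi)\ne0$.

\begin{corollary}\label{cor:hyp}
A homogeneous hyperbolic operator $P(D)$ is surjective on~$\DD(X)$
if and only if $d_X$ is quasiconcave on each segment in~$X$ that is parallel to a line from~$\mathcal R$.
\end{corollary}

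\begin{proof}
Since $P_*$ divides~$P$ and $P$ divides~$P_*^m$, we may assume that $P=P_*$.
By Corollaries~\ref{cor:product} and~\ref{cor:hom} and Lemma~\ref{lem:MP}(i),
it suffices to show that $\mathcal R\subseteq\cB^0(P)$ and that each $E\in\cB^0(P)$ contains a line from~$\mathcal R$.
Let $\mathcal L$ be the closure of the set of classes $[P(\xi+r\,\cdot)]$ with $r\geqslant1$.
By homogeneity, $\mathcal L$ is invariant under real translations and all positive dilations.
It contains the class of $\lara{\nabla P(\xi)}{\cdot}$ for each real simple zero~$\xi$ of~$P$.
Since $\mathcal L$ is closed, $\mathcal R\subseteq\cB^0(P)$.

Given $E\in\cB^0(P)$, choose $[Q]\in\mathcal L$ vanishing on~$E^\perp$ with $\dim\Lambda(Q)$ maximal.
Replacing $Q$ by~$Q^\flat$, we make it homogeneous.
For $\theta\in E^\perp$ the polynomial~$Q_\theta$ again vanishes on~$E^\perp$,
so Lemma~\ref{lem:loc} and maximality give $E^\perp\subseteq\Lambda(Q)$.
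For any real zero~$\theta$ of~$Q$, the polynomial~$Q_\theta$ then vanishes on~$E^\perp$ as well, and hence $\theta\in\Lambda(Q)$.
By Hurwitz's theorem, $Q$ has no zeros in $\R^n\pm i\Gamma$.
Fix $N\in\Gamma$. Then $Q(N)\ne0$, and $\tau\mapsto Q(\xi+\tau N)$ has a real root for every real~$\xi$.
Therefore $\Lambda(Q)$ is a hyperplane~$e^\perp$ with $e\in E$, and $Q$ is a multiple of a power of $\lara e\cdot$.

Let $P_\nu\to Q$ be suitably normalized rescalings of~$P$.
The discriminants of $\tau\mapsto P_\nu(\zeta+\tau N)$ are nonzero polynomials in $\zeta\in e^\perp+ie^\perp$ of bounded degree.
After normalization they converge, along a subsequence, to a nonzero polynomial.
So for large~$\nu$ they have no zeros on a fixed complex ball with real center.
On this ball there are holomorphic simple roots $\tau_\nu(\zeta)$ that tend to zero uniformly and are real at real points.
By the Cauchy estimates, ${\rm d}\tau_\nu\to0$ at the center.
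The corresponding tangent hyperplanes of the real zero set of~$P$ thus tend to~$e^\perp$, i.e., $\R e\in\mathcal R$.
\end{proof}

\section{Parameter-dependent linear systems\\ of partial differential equations}\label{sec:systems}

Square systems reduce to scalar equations by linear algebra.

\begin{theorem}
Let $A$ be a $p\times p$ matrix of polynomials in $n$ variables with nonconstant determinant,
and let $\Omega\subseteq\R^k_t\times\R^n_x$ be open, $k\geqslant1$.
Then $A(D_x)$ is surjective on $\DD(\Omega)^p$
if and only if $\Omega$ satisfies the minimum principle along $\{0\}\times E$ for every $E\in\cB^0(\det A)$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:param}, we have to show that $A(D_x)$ is surjective exactly when $(\det A)(D_x)$ is.
One implication follows by using the adjugate matrix. For the other we use McCoy's classical argument.
If $(\det A)(D_x)$ is not surjective, then $\det A$ annihilates a nonzero element~$\ell$ of the algebraic dual of $\DD(\Omega)$,
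viewed as a module over the polynomial ring.
Let $q<p$ be the largest order of a minor of~$A^{\mathsf T}$ that does not annihilate~$\ell$, the minor of order zero being~$1$.
Extend this minor to a $q\times(q+1)$ submatrix.
Multiply~$\ell$ by the signed maximal minors of this submatrix, and complete the result by zeros to a $p$-tuple.
This tuple is nonzero. It is annihilated by~$A^{\mathsf T}$, since all minors of order $q+1$ annihilate~$\ell$.
Hence $A(D_x)$ is not surjective.
\end{proof}

\appendix

\section{Gaussian transforms and singular supports}\label{sec:appendix}

Here we prove Lemma~\ref{lem:detect}, keeping the notation of Section~\ref{sec:symbols}.

\begin{lemma}\label{lem:smooth}
Let $(\xi_\nu,\lambda_\nu)$ be admissible, $w\in\{u,f\}$ and $x_0\notin\ssupp w$.
Then there is $c\in(0,1]$ such that, for all large~$\nu$,
\[
|T_{\lambda_\nu}w(x,\xi_\nu+\lambda_\nu\zeta)|\leqslant e^{-c\lambda_\nu}\quad\mbox{if}\quad|x-x_0|\leqslant c,\quad|\zeta|\leqslant1.
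\]
\end{lemma}

\begin{proof}
Write $w=g_l+w_1$, where $w_1\in\EE(\R^n)$ vanishes on a ball of radius~$3\rho$ about~$x_0$.
Put $\xi:=\xi_\nu+\lambda_\nu\zeta$. For $|x-x_0|\leqslant\rho$ and suitable constants $C_1$ and~$M_1$,
\[
|T_{\lambda_\nu}w_1(x,\xi)|\leqslant C_1(|\xi|+\lambda_\nu)^{M_1}e^{-\lambda_\nu\rho^2/2}=e^{-\lambda_\nu\rho^2/2+o(\lambda_\nu)}.
\]
Fourier inversion for~$g_l$ gives
\[
|T_{\lambda_\nu}g_l(x,\xi)|\leqslant(2\pi\lambda_\nu)^{-n/2}\int|\hat g_l(\eta)|\,e^{-|\xi-\eta|^2/(2\lambda_\nu)}\,{\rm d}\eta.
\]
By~\eqref{eq:omega}, the region $|\eta|\geqslant|\xi_\nu|/2$ contributes at most $e^{-\omega(|\xi_\nu|)}$ for large~$\nu$.
On its complement $|\xi-\eta|\geqslant|\xi_\nu|/4$, so the rest is $O(e^{-|\xi_\nu|^2/(32\lambda_\nu)})$.
Both terms are $O(e^{-\lambda_\nu})$ by~\eqref{eq:adm}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:detect}]
(i) If $x_0\notin\ssupp u$, then $\cS(x_0)=\varnothing$ by Lemma~\ref{lem:smooth}.

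Let $x_0\in\ssupp u$. Fix $\rho\in(0,1]$ and a test function~$\chi$
that equals one near~$x_0$ and is supported in the ball of radius~$\rho$ about~$x_0$.
Since $\chi u$ is not smooth, there are $q\in\mathbb N$ and arbitrarily large~$\eta$ with $|\widehat{\chi u}(\eta)|\geqslant|\eta|^{-q}$.
For such~$\eta$ put
\[
\lambda:=(q+1)\rho^{-2}\log|\eta|,\qquad\psi(y):=\chi(y)e^{\lambda|y-x_0|^2/2}.
\]
For each~$j$ we have $|\hat\psi(\theta)|\leqslant C_j\lambda^je^{\lambda\rho^2/2}(1+|\theta|)^{-j}$, with $C_j$ independent of~$\eta$.
Factoring $\chi u=\psi\cdot e^{-\lambda|y-x_0|^2/2}u$, we obtain
\[
|\eta|^{-q}\leqslant\int|\hat\psi(\eta-\xi)|\,|T_\lambda u(x_0,\xi)|\,{\rm d}\xi.
\]
The factor $e^{\lambda\rho^2/2}$ is a fixed power of~$|\eta|$.
By~\eqref{eq:poly} and the bound on~$\hat\psi$ with $j$ large, the region $|\xi-\eta|\geqslant|\eta|/2$ contributes $O(|\eta|^{-q-1})$.
On the remaining region we use the bound with $j=n+1$.
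For large~$\eta$, it follows that some~$\xi$ with $|\xi-\eta|\leqslant|\eta|/2$ satisfies
\[
|T_\lambda u(x_0,\xi)|\geqslant|\eta|^{-q-1}e^{-\lambda\rho^2/2}=e^{-3\lambda\rho^2/2}.
\]
We do this for $\rho=1/\nu$, taking $\eta$ so large that
$|\xi|\geqslant\nu$, $\log|\xi|\leqslant\lambda/\nu^2$ and $\lambda\leqslant\omega(|\xi|)/\nu$.
This is possible because $\omega(s)/\log s\to\infty$.
The resulting pairs $(\xi_\nu,\lambda_\nu)$ satisfy~\eqref{eq:adm}.
By compactness, the classes $[P(\xi_\nu+\lambda_\nu\,\cdot)]$ converge along a subsequence.
This subsequence is admissible and has $\Phi_1(x_0,0)=0$.

(ii) Let $x_0\notin\ssupp f$, and let $(\xi_\nu,\lambda_\nu)$ be admissible with a constant symbol. For large~$\nu$,
\[
P(\xi_\nu+\lambda_\nu\zeta)=a_\nu\big(1-R_\nu(\zeta)\big),
\]
where $a_\nu=P(\xi_\nu)$ and the polynomials~$R_\nu$, of degree at most~$m$, tend to zero.
Comparing the terms of degree~$m$, we see that $|a_\nu|\to\infty$.
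Let $v_\nu$ be given by~\eqref{eq:v}, and let $h_\nu$ be defined in the same way with $f$ in place of~$u$.
These functions are convolutions of $e^{-i\lara\cdot{\xi_\nu}}u$ and $e^{-i\lara\cdot{\xi_\nu}}f$ with a Gaussian.
Hence $P(\xi_\nu+D_z)v_\nu=h_\nu$, that is,
\begin{equation}\label{eq:neumann}
v_\nu=a_\nu^{-1}h_\nu+R_\nu(D_z/\lambda_\nu)v_\nu.
\end{equation}
Take $c$ from Lemma~\ref{lem:smooth} for $w=f$.
For large~$\nu$, on the complex ball $|z-x_0|\leqslant c$ we have
$|h_\nu|\leqslant e^{-c\lambda_\nu/2}$ and, by~\eqref{eq:subexp}, $|v_\nu|\leqslant e^{\lambda_\nu}$.
Denote by $m_\nu(s)$ the maximum of $|v_\nu|$ over $|z-x_0|\leqslant s$.
The Cauchy estimates and~\eqref{eq:neumann} give
\[
m_\nu(s-1/\lambda_\nu)\leqslant e^{-c\lambda_\nu/2}+\varepsilon_\nu m_\nu(s)\quad\mbox{for}\quad1/\lambda_\nu\leqslant s\leqslant c,
\]
where $\varepsilon_\nu\to0$ is a fixed multiple of the norm of~$R_\nu$.
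Iterating $\lfloor c\lambda_\nu/2\rfloor$ times from $s=c$, we find for large~$\nu$ that
\[
m_\nu(c/2)\leqslant2e^{-c\lambda_\nu/2}+\varepsilon_\nu^{\lfloor c\lambda_\nu/2\rfloor}e^{\lambda_\nu}\leqslant3e^{-c\lambda_\nu/2}.
\]
Therefore $\Phi_1(x_0,0)\leqslant-c/2$, and so no constant belongs to~$\cS(x_0)$.
\end{proof}

\begin{thebibliography}{99}
\footnotesize
\itemsep=0ex

\bibitem{ABG}
Atiyah M.F., Bott R. and G\aa rding L.,
Lacunas for hyperbolic differential operators with constant coefficients.~I,
{\it Acta Math.} {\bf 124} (1970), 109--189.

\bibitem{BD}
Bonet J. and Doma\'nski P.,
Parameter dependence of solutions of differential equations on spaces of distributions and the splitting of short exact sequences,
{\it J.~Funct. Anal.} {\bf 230} (2006), 329--381.

\bibitem{BKP}
Boyko V.M., Kunzinger M. and Popovych R.O.,
Parameter-dependent linear ordinary differential equations and topology of domains,
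arXiv:1901.02059.

\bibitem{CK}
Cia\'s T. and Kalmes T.,
From zero solutions with partially bounded supports to solvability and Runge approximation for partial differential equations,
arXiv:2607.19272.

\bibitem{DK}
Debrouwere A. and Kalmes T.,
Linear topological invariants for kernels of convolution and differential operators,
arXiv:2204.11733.

\bibitem{DH}
Duistermaat J.J. and H\"ormander L.,
Fourier integral operators.~II,
{\it Acta Math.} {\bf 128} (1972), 183--269.

\bibitem{FK}
Frerick L. and Kalmes T.,
Some results on surjectivity of augmented semi-elliptic differential operators,
{\it Math. Ann.} {\bf 347} (2010), 81--94.

\bibitem{H1962}
H\"ormander L.,
On the range of convolution operators,
{\it Ann. of Math. (2)} {\bf 76} (1962), 148--170.

\bibitem{H1972}
H\"ormander L.,
On the singularities of solutions of partial differential equations with constant coefficients,
{\it Israel J. Math.} {\bf 13} (1972), 82--105.

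\bibitem{H1983}
H\"ormander L.,
{\it The analysis of linear partial differential operators. II. Differential operators with constant coefficients},
Springer-Verlag, Berlin, 1983.

\bibitem{K2011}
Kalmes T.,
Every $P$-convex subset of $\R^2$ is already strongly $P$-convex,
{\it Math.~Z.} {\bf 269} (2011), 721--731, arXiv:0907.3037.

\bibitem{K2012a}
Kalmes T.,
The augmented operator of a surjective partial differential operator with constant coefficients need not be surjective,
{\it Bull. Lond. Math. Soc.} {\bf 44} (2012), 610--614, arXiv:1105.4805.

\bibitem{K2012b}
Kalmes T.,
Some results on surjectivity of augmented differential operators,
{\it J.~Math. Anal. Appl.} {\bf 386} (2012), 125--134.

\bibitem{K2019}
Kalmes T.,
Surjectivity of differential operators and linear topological invariants for spaces of zero solutions,
{\it Rev. Mat. Complut.} {\bf 32} (2019), 37--55, arXiv:1408.4356.

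\bibitem{Le}
Lebeau G.,
Deuxi\`eme microlocalisation sur les sous-vari\'et\'es isotropes,
{\it Ann. Inst. Fourier (Grenoble)} {\bf 35} (1985), no.~2, 145--216. (French)

\bibitem{Li}
Liess O.,
{\it Conical refraction and higher microlocalization},
Lecture Notes in Mathematics, 1555, Springer-Verlag, Berlin, 1993.

\bibitem{Sj}
Sj\"ostrand J.,
Singularit\'es analytiques microlocales,
{\it Ast\'erisque} {\bf 95} (1982), 1--166. (French)

\end{thebibliography}

\end{document}
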